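\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\cH}{\mathcal H}
\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\La}{\Lambda}
\renewcommand{\Pr}{\mathbf{Pr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj}{Conjecture}

\begin{document}
\title{Hamilton cycles in highly connected cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thomassen conjectured that every cubic graph of sufficiently large cyclic edge-connectivity is Hamiltonian. We prove a polylogarithmic version. A large cubic graph on $n$ vertices is Hamiltonian if its girth is at least $C\log\log n$ and every cut with at least $2\log^A n$ vertices on each side has at least $\log^A n$ edges, where $A$ and $C$ are absolute constants. No randomness, expansion or symmetry is assumed.
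\end{abstract}

\section{Introduction}

In sparse random graphs, Hamiltonicity begins at minimum degree three. Robinson and Wormald \cite{RW} proved that almost all cubic graphs are Hamiltonian. Bohman and Frieze \cite{BF} proved the same for $G_{\rm 3-out}$, in which every vertex picks three random neighbors; two choices do not suffice. Anastos and Frieze \cite{AF} treated the random graph with $cn$ edges and minimum degree three, for $c\ge 2.66\ldots$. These proofs rely on second moments or on random edges held in reserve. They do not say what it is about the graph itself that makes degree three enough.

For graphs of large degree, one answer is expansion. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} showed that an $(n,d,\lambda)$-graph is Hamiltonian once $d/\lambda$ exceeds a large constant. Brada\v{c} and Janzer \cite{BJ} allow much weaker expansion, for regular graphs of at least polylogarithmic degree that are bipartite or far from bipartite. Neither theorem applies to cubic graphs. There the expected answer is simpler: connectivity alone should be enough. Recall that a graph is cyclically $k$-edge-connected if no set of fewer than $k$ edges separates two cycles.

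\begin{conj}[Thomassen, see \cite{MM}]
There is a $k$ such that every cyclically $k$-edge-connected cubic graph is Hamiltonian.
\end{conj}

\noindent
A Hamiltonian cubic graph is 3-edge-colorable. So this would also bound the cyclic connectivity of snarks, a well-known problem going back to Jaeger and Swart \cite{JS}.

A cyclically $k$-edge-connected cubic graph has no short cycle, and no small cut between two large parts. We prove that these two properties do force a Hamilton cycle when ``short'' and ``small'' are allowed to grow slowly with $n$.

\begin{theorem}\label{th1}
There are constants $A$ and $C$ such that the following holds for all sufficiently large $n$. Let $G$ be a cubic graph on $n$ vertices, and suppose that
\begin{itemize}
\item[\rm(G1)] $G$ has girth at least $C\log\log n$, and
\item[\rm(G2)] every cut of $G$ with at least $2\log^A n$ vertices on each side has at least $\log^A n$ edges.
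\end{itemize}
Then $G$ is Hamiltonian. In particular, $G$ is 3-edge-colorable.
\end{theorem}

Neither hypothesis can be dropped. Replacing one vertex of a cubic graph by the Petersen graph minus a vertex destroys Hamiltonicity without creating a small cut between large parts. Replacing every vertex of the Petersen graph by a cubic graph of large girth minus a vertex gives non-Hamiltonian graphs of logarithmic girth; see also Kochol \cite{Ko}.

Condition (G2) is far weaker than expansion, since it allows half of the graph to be attached to the other half by only $\log^An$ edges. Conversely, suppose (G1) holds with $C$ large, and let $S$ be the smaller side of a cut violating (G2). Then $G[S]$ has average degree more than $5/2$, so $|S|>\log^{A+1}n$ by the Moore bound \cite{AHL}. Thus (G2) follows from (G1) as soon as every set $S$ of at most $n/2$ vertices has $|S|/\log n$ edges leaving it.

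Theorem~\ref{th1} does not prove Thomassen's conjecture, because its parameters depend on $n$. It also does not contain the theorem of Robinson and Wormald, because a random cubic graph has a few short cycles.

Several ingredients of the proof come from elsewhere. Switching gadgets were used for spanning structures in \cite{HMMP,DMMPS}, and ours is a variant of the zigzag absorber found in \cite{Mo}. Joining vertices of an expander by random walks goes back to Broder, Frieze and Upfal \cite{BFU}; see also \cite{BJ}. Halving along trails is a standard device in edge-coloring \cite{Ga}. Sampling against all cuts at once is due to Karger \cite{Ka}, and was applied to matchings in \cite{GKK}.

Section~\ref{Proof} derives Theorem~\ref{th1} from two main lemmas. The first is proved in Section~\ref{sec:hubs}, and the second in Sections~\ref{sec:explore} and~\ref{sec:cuts}.

\section{Proof of Theorem~\ref{th1}}\label{Proof}

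We look for a perfect matching whose complement is a single cycle. There are three steps. First we set aside subgraphs called hubs. A hub can join up all the paths that enter it, provided that one linear equation holds. Next we round a fractional perfect matching on the rest of the graph at random, so that its complement consists of paths from hub to hub. Finally we alter the matching along a sparse family of paths, so that the equation holds at every hub.

Let $G=(V,E)$ satisfy (G1) and (G2), and write $\partial S$ for the set of edges leaving $S$. Set
\[ K=\log^A n,\qquad g=\lfloor C\log\log n\rfloor, \]
and let $D$ be the least power of 2 that is at least $K$. The letter $c$ and the $O(\cdot)$ notation stand for absolute positive constants. In particular, the exponent in $\log^{O(1)}n$ never depends on $A$ or $C$. We choose $A$ large, then $C$ large, and then $n$ large.

\subsection{Hubs}

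Suppose that $V$ is partitioned into a set $U$ and sets $W_h$, $h\in\cH$, called {\bf hubs}. Suppose that each edge meeting $U$ has a weight $m(e)\in\{0,1,2,3,4\}$, and that the weights at each vertex of $U$ add up to 4. An edge is {\bf live} if $1\le m(e)\le3$. A live edge that meets a hub is a {\bf port}. Let $U'$ be the set of vertices of $U$ that lie on live edges. Let $G_U$ be the graph formed by the edges of weight at most 3, where the hub end of each port is regarded as a separate leaf.

A {\bf dart} is an edge with a direction. We use two Markov chains on the darts of $G_U$, the first of them on live darts only. Having entered a vertex $v\in U$ along $e$, the chains leave $v$ along $f\ne e$ with probabilities
\begin{equation}\label{chains}
p_1(e,f)=\frac{m(f)}{4-m(e)}\qquad\text{and}\qquad p_2(e,f)=\frac{m(f')}{4-m(e)},
\end{equation}
where $f'$ is the third edge at $v$. Both chains stop on reaching a leaf.

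Each port will have a sign $s(e)=\pm1$. For a set of edges $M$, the {\bf imbalance} $b\in\mathbb Z^{\cH}$ is given by
\[ b(h)=\sum_{e\text{ port of }h}s(e)1_M(e). \]

\begin{lemma}\label{lem:hubs}
We can choose a non-empty family of hubs, weights, signs, a set $U^*\subseteq U'$ and a number $\La=\log^{O(1)}n$ so that the following hold.
\begin{itemize}
\item[\rm(H1)] Each hub has $D$ ports of each sign, all of weight 1, and its other edges to $U$ have weight 4. The ports end at distinct vertices of $U^*$. Every vertex of $U^*$ has weights $2,1,1$. The edges of weight 2 form vertex-disjoint paths of at most four edges. The size of $U'$ is even.
\item[\rm(H2)] From any dart, each chain can reach $U^*$ or a leaf within 10 steps.
\item[\rm(H3)] Every $v\in U'$ has a {\bf route}, which is a path of live edges from $v$ to a leaf. If $v\in U^*$ then its route lies in the graph $G^*$ consisting of $G[U^*]$ and the ports. No edge lies on more than $\La$ routes.
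\item[\rm(H4)] Identify each vertex of $G^*$ with the hub at which its route ends, and each leaf with its own hub. In the resulting multigraph $\Gamma$ on $\cH$, every cut has at least $K/\La$ edges.
\item[\rm(H5)] Let $M$ consist of the edges of weight 4 and some live edges, and cover each vertex of $U$ exactly once. Suppose that $G_U-M$ has no cycle, that its paths join the hubs into a connected graph, and that $b=0$. Then $G$ is Hamiltonian.
\end{itemize}
\end{lemma}

\noindent
Lemma~\ref{lem:hubs} is proved in Section~\ref{sec:hubs}. We may take $\La\ge\log n$. Set
\[ L=\lceil\La^2\log^2n\rceil,\qquad Q=(11L)^8,\qquad K_1=K/\La, \]
and choose $A$ so large that $K_1\ge Q^{50}$.

\subsection{The rounding}

Call the maximal paths of weight-2 edges {\bf links}, and call an edge {\bf odd} if its weight is 1 or 3. Each end of a link meets two odd edges. We round in three stages.

\begin{enumerate}
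\item[0.] For each link, choose one of the three pairings of the four odd edges at its ends uniformly at random. At a vertex with weights $3,1,0$, pair the two odd edges. Following the pairs splits the odd edges into {\bf trails}. A trail runs along a link when the paired edges are at opposite ends of it, so each link is used by two trails or by none.
\item[1.] Along each trail, add $+1$ and $-1$ alternately to the weights, with a fair coin deciding the phase. Then divide all weights by 2. The new weights $m'$ are integers and add up to 2 at each vertex of $U$. The components formed by the edges with $m'=1$ are the {\bf half-paths}.
\item[2.] Take every second edge of each half-path, with a fair coin deciding the phase. These edges and the edges with $m'=2$ form $M$. The components of $G_U-M$ that have an edge are the {\bf strands}.
\end{enumerate}

To be precise about the coins, we order the ports and give each port two coins, one for Stage 1 and one for Stage 2. A trail or half-path uses the coin of its first port to decide what happens on that port. The pairings and coins are independent. The rounding is undefined if some trail or half-path is closed, but we will show that this can be avoided.

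For a half-path $P$, let $z_P\in\{0,1\}$ indicate whether its first port is in $M$. Let $a_P$ be the change in $b$ when $z_P$ goes from 0 to 1. So $a_P$ is a sum of two signed unit vectors, one for each end of $P$. We have $b=b_1+b_2$, where
\[ b_1(h)=\frac12\sum_{e\text{ port of }h}s(e)m'(e),\qquad b_2=\sum_P\Big(z_P-\frac12\Big)a_P. \]

We test these vectors against all non-zero $\s\in\{0,\pm1\}^{\cH}$. If the route of $v$ has $r$ edges and ends with the port $f$ of the hub $h$, put $y(v)=(-1)^rs(f)\s(h)$. At the leaf of $f$ put $y=s(f)\s(h)$. For a live edge $e=uv$ put $w_e=y(u)+y(v)$, and let
\[ \kappa(\s)=|\{e\text{ live}:w_e\ne0\}|. \]
The signs at each hub add up to zero, so
\begin{equation}\label{flux}
\s\cdot b_1=\sum_{e\text{ live}}\Big(\frac{m'(e)}2-\frac{m(e)}4\Big)w_e,\qquad
\s\cdot b_2=\sum_{e\text{ live}}\Big(1_M(e)-\frac{m'(e)}2\Big)w_e.
\end{equation}
The alternating sum of $w$ along a path telescopes. For a half-path $P$ it equals $\pm\s\cdot a_P$. Hence at most $\kappa(\s)$ half-paths have $\s\cdot a_P\ne0$.

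Call $\s$ {\bf heavy} if $\kappa(\s)\ge\sqrt{K_1}$ and {\bf light} otherwise. A light vector occurs, for instance, when $G$ is bipartite. Write $d(X)$ for the number of edges of $\Gamma$ leaving $X\subseteq\cH$.

\begin{lemma}\label{lem:count}
At most $2n^{4t/K_1}$ sets $X$ have $d(X)\le t$, and at most $4n^{12t/K_1}$ vectors have $\kappa(\s)\le t$. If $\s_0$ is light, then it has no zero entry, and $\kappa(\s)\ge K_1/2$ for all $\s\ne\pm\s_0$.
\end{lemma}

\begin{proof}
The first statement follows from (H4) and Karger's bound on the number of small cuts \cite{Ka}. If $X$ is the support of $\s$, then $d(X)\le\kappa(\s)$. If $\s$ and $\s'$ have the same support and differ on the set $Y$, then each edge of $\Gamma$ leaving $Y$ is counted by $\kappa(\s)$ or by $\kappa(\s')$. So $d(Y)\le\kappa(\s)+\kappa(\s')$. The other statements follow.
\end{proof}

Since $K_1\ge Q^{50}$, Lemma~\ref{lem:count} gives
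\begin{equation}\label{union}
\sum_{\s\text{ heavy}}e^{-\kappa(\s)/Q^{11}}+\sum_{\emptyset\ne X\subsetneq\cH}e^{-d(X)/Q^{11}}=o(1/K_1).
\end{equation}

\begin{lemma}\label{lem:round}
Some outcome of the rounding has the following properties.
\begin{itemize}
\item[\rm(a)] Every trail, half-path and strand is a path of at most $L$ edges between two leaves. If a strand meets a half-path, their intersection is a single edge.
\item[\rm(b)] If $\s$ is heavy, then $|\s\cdot b_1|$ and $|\s\cdot b_2|$ are at most $\kappa(\s)/Q^5$, and at least $\kappa(\s)/Q^3$ half-paths have $\s\cdot a_P\ne0$. If $\s$ is light, then $\s\cdot b=0$.
\item[\rm(c)] For every $\emptyset\ne X\subsetneq\cH$, at least $d(X)/Q^3$ half-paths and at least $d(X)/Q^3$ strands join $X$ to $\cH\setminus X$.
\end{itemize}
\end{lemma}

\noindent
Lemma~\ref{lem:round} is proved in Section~\ref{sec:cuts}. Fix such an outcome. It gives everything needed for (H5) except $b=0$.

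\subsection{Removing the imbalance}

Two half-paths {\bf conflict} if some strand meets both. Each half-path has at most $L^2$ conflicts. Mark each half-path independently with probability $1/(2L^2)$, and keep the marked ones that conflict with no other marked one. By a further independent thinning we get a conflict-free family $I$ that contains each half-path with probability exactly $p=1/(4L^2)$. Put
\[ b^I=b-\sum_{P\in I}\Big(z_P-\frac12\Big)a_P. \]

The events $\{P\in I\}$ have a dependency graph of maximum degree less than $Q$. So do the events that a given strand meets no member of $I$, and each of these has probability at least $1/2$. We use Janson's inequality \cite[Theorem 2.1]{Ja}: for such a dependency graph, a sum of $N$ variables, each confined to an interval of length 2, deviates from its mean by $t$ with probability at most $2e^{-t^2/(2QN)}$. The mean of $\s\cdot(b-b^I)$ is $p\,\s\cdot b_2$. So Lemma~\ref{lem:round} and \eqref{union} show that some $I$ has the following properties. For all heavy $\s$,
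\[ \sum_{P\in I}|\s\cdot a_P|\ge\frac{p\kappa(\s)}{2Q^3}\qquad\text{and}\qquad|\s\cdot b^I|\le\frac{p\kappa(\s)}{20Q^3}. \]
For all $\emptyset\ne X\subsetneq\cH$, the cut defined by $X$ is crossed by at least $pK_1/(2Q^3)$ members of $I$, and by a strand that meets no member of $I$.

If there is a light vector $\s_0$, remove from $I$ the at most $\sqrt{K_1}$ paths with $\s_0\cdot a_P\neq0$. Then $\s_0\cdot b^I=\s_0\cdot b=0$. For any other $\s\neq\pm\s_0$ we have $\kappa(\s)\ge K_1/2$, so the two estimates above change negligibly. In either case every cut is now crossed by at least four members of $I$, and
\begin{equation}\label{dual}
|\s\cdot b^I|\le\frac14\sum_{P\in I}|\s\cdot a_P|
\end{equation}
for all $\s\in\{0,\pm1\}^{\cH}$.

A real vector $\s$ is the integral over $t>0$ of the vectors $\mathrm{sign}(\s)1_{\{|\s|>t\}}$, and each term $|\s\cdot a_P|$ is additive over this decomposition. So \eqref{dual} holds for all real $\s$. By the separation theorem there is $\zeta\in[1/4,3/4]^I$ such that
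\begin{equation}\label{system}
\sum_{P\in I}\zeta_Pa_P=r,\qquad\text{where }\ r=\sum_{P\in I}z_Pa_P-b.
\end{equation}

We now apply the theorem of Edmonds and Johnson \cite{EJ} on bidirected graphs (see \cite[Chapter 36]{Sch}). For $X\subseteq\cH$, let $\delta(X)$ be the set of $P\in I$ with exactly one end in $X$. The theorem says that the convex hull of the $0/1$ solutions of \eqref{system} is determined by \eqref{system}, the bounds $0\le\zeta\le1$, and the inequalities
\[ \sum_{P\in\delta(X)\setminus J}\zeta_P+\sum_{P\in J}(1-\zeta_P)\ge1\qquad\Big(J\subseteq\delta(X),\ \ |J|+\sum_{h\in X}r(h)\text{ odd}\Big). \]
Our $\zeta$ satisfies these when $\emptyset\ne X\ne\cH$, because $|\delta(X)|\ge4$. There is no inequality for $X=\emptyset$. There is none for $X=\cH$ either, since $\sum_hr(h)$ has the same parity as the number of ports in $M$, and hence as $|U'|$. So \eqref{system} has a $0/1$ solution. Use it as the new phases of the paths in $I$. The new matching has $b=0$.

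It remains to check that no cycle has been created. A strand meets at most one member of $I$, and meets it in a single edge. So when we delete the old strand edges of a path $P\in I$, each vertex of $P$ in $U$ becomes the end of its own path to a leaf, and this path avoids the rest of $I$. Each new edge on $P$ joins two such paths, or joins one of them to a leaf. Hence there is no cycle. The strands that avoid $I$ are unchanged and connect the hubs. By (H5), $G$ is Hamiltonian. \qed

\section{Building the hubs: Proof of Lemma~\ref{lem:hubs}}\label{sec:hubs}

We will show that every non-empty $S\subseteq V$ with $|\partial S|\le|S|/\log^9n$ contains a certain gadget. The hubs will come from a maximal family of disjoint gadgets.

\subsection{Connecting darts}

To control parities we work in the bipartite double cover $\hat G$ of $G$, whose color classes we call {\bf sides}. Let $\ell=\lfloor g/10\rfloor$. A {\bf step} is a path of $\ell$ or $\ell+1$ edges in $\hat G$. Each vertex is an end of $\Delta=9\cdot2^{\ell-1}$ steps.

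\begin{lemma}\label{lem:nest}
Let $\log^{-9}n\le\phi\le\log^{-3}n$, and let $S\subseteq V(\hat G)$ be non-empty with $|\partial S|\le\phi|S|$. There are a non-empty $S'\subseteq S$ with $|\partial S'|\le\phi|S'|\log^2n$, and a graph $\Pi$ whose edges are steps contained in $S$, such that
\begin{itemize}
\item[\rm(i)] $\Pi$ has minimum degree at least $\Delta/4$, and every set $X$ of at most half its vertices has at least $\phi\Delta|X|$ edges leaving it;
\item[\rm(ii)] every vertex within distance 4 of $S'$ has degree at least $0.99\Delta$ in $\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with the graph on $S$ formed by all steps contained in $S$, regarded as one part. Repeatedly delete a vertex of degree less than $\Delta/4$, or split a part along a cut that violates (i). At the end all parts satisfy (i).

Let the deficiency of a vertex be $\Delta$ minus its degree. The total deficiency is initially at most $(\ell+1)\phi\Delta|S|$. A vertex is on the smaller side of at most $\log_2(2n)$ splits, so the splits add $O(\phi\Delta|S|\log n)$. Each deletion lowers the total deficiency of the remaining vertices by at least $\Delta/2$. Call a vertex {\em sound} if it survives with degree at least $0.99\Delta$. Then all but $O(\phi|S|\log n)$ vertices of $S$ are sound, and the neighbors of a sound vertex lie in $S$.

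For adjacent vertices of $\hat G$, at least $2^\ell=2\Delta/9$ vertices are joined by a step to both. So adjacent sound vertices lie in the same part. Let $S''$ be the set of vertices whose ball of radius 4 consists of sound vertices. Then $|S\setminus S''|=O(\phi|S|\log n)$. Summed over all parts $\Pi$, the sets $S''\cap V(\Pi)$ have at most $3|S\setminus S''|$ boundary edges. By averaging, one of them can be taken as $S'$.
\end{proof}

Let $\tau=\lceil\log^{20}n\rceil$. By (i) and the Cheeger inequality \cite{SJ}, the lazy random walk on $\Pi$, with stationary distribution $\pi$, satisfies
\begin{equation}\label{mix}
\tfrac12\pi(v)\le\Pr(\text{at $v$ after $t$ moves})\le\tfrac32\pi(v)\qquad(t\ge\tau)
\end{equation}
from every starting vertex.

A subgraph $W$ of $G$ is {\bf $\rho$-clean} if there is no non-backtracking walk of length between 1 and $\rho$ that has both ends in $W$ and uses no edge of $W$. A subgraph of $\hat G$ is $\rho$-clean if it projects injectively onto a $\rho$-clean subgraph of $G$. A dart is {\bf free} if its tail is in $W$ and its edge is not. Adding pendant edges along any set of free darts turns a $\rho$-clean subgraph into a $(\rho-2)$-clean one.

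\begin{lemma}\label{lem:connect}
Let $\Pi$ be as in Lemma~\ref{lem:nest}. Let $W\subseteq\hat G$ be $\rho$-clean with at most $K^2$ vertices, where $10^{-5}\ell\le\rho\le\ell$. Suppose we are given disjoint pairs of free darts whose tails have degree at least $0.99\Delta$ in $\Pi$. Then we can join the two darts of each pair by a path in $S$ of length at most $\log^{21}n$, so that the paths are internally disjoint from $W$ and from each other, and their union with $W$ is $\lfloor\rho/10\rfloor$-clean.
\end{lemma}

\noindent
If the two darts have the same tail, the path is a cycle. Each path has more than $\rho$ edges, because $W$ is $\rho$-clean.

\begin{proof}
For each given dart choose, uniformly and independently, a step of $\Pi$ that begins with it. There are at least $\Delta/4$ choices. Call these {\em end steps}, and call the first $\lfloor\rho/3\rfloor$ edges of an end step its {\em stub}. For each pair, join the far ends of its end steps by a lazy walk on $\Pi$ with $3\tau$ moves, conditioned to arrive. The non-trivial moves are {\em middle steps}. All distances below are measured in $G$.

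In an unconditioned walk, each possible step has probability at most $4/\Delta$, and balls of radius $\ell+1$ are trees. So a step from a given vertex contains a given vertex at distance $j$ with probability $O(2^{-j})$. It also ends within distance $\ell/2$ of a given vertex $x$ with probability $O(2^{-\ell/2})$. Hence, given where one step starts, the {\em following} step contains $x$ with probability $O(2^{-\ell/2})$.

The conditioning costs only a constant factor. Split the $3\tau$ moves into three blocks of $\tau$ moves. Any two given moves miss one of the blocks. By \eqref{mix} and reversibility, the law of everything outside that block is at most 3 times the law of two independent unconditioned walks, one started from each dart.

Call two steps {\em neighbors} if they are equal, or if they are consecutive in the same walk and not both end steps. By the estimates above and a union bound, the following statement fails with probability $O((K^2\tau\ell)^22^{\rho/10-\rho/3})$, which is $o(1)$ since $C$ is large.
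\begin{itemize}
\item[$(*)$] Take two vertices, each from $W$ or from a specified step, at distance at most $\rho/10$. Then either their steps are neighbors, or each of them is taken from $W$ or from a stub.
\end{itemize}

Fix an outcome satisfying $(*)$, and cancel the backtracking between consecutive steps. Distinct stubs are disjoint outside $W$, since $W$ is $\rho$-clean. So by $(*)$ no step is cancelled completely, and the given darts survive.

Suppose the resulting paths have a forbidden intersection, or their union with $W$ is not $\lfloor\rho/10\rfloor$-clean. Then two distinct positions in the union are joined by a non-backtracking walk $R$ of length between 0 and $\rho/10$ that uses no edge of the union. Apply $(*)$. If the ends of $R$ come from neighboring steps, we get a cycle of length at most $2\ell+2+\rho/10<g$. Otherwise we extend $R$ along the stubs back to $W$, and contradict the assumption that $W$ is $\rho$-clean.
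\end{proof}

\subsection{The gadget}

The Bene\v{s} network \cite{Be} is an acyclic digraph with $D$ inputs, $D$ outputs and $O(D\log D)$ vertices, with all in-degrees and out-degrees at most 2. In it, any set of inputs can be joined to any equally large set of outputs by vertex-disjoint paths. Replace each vertex $v$ by an edge $v^-v^+$ and each arc $uv$ by an edge $u^+v^-$. Attach a leaf to $v^-$ for each input $v$, and to $v^+$ for each output $v$. This gives a bipartite graph $B_0$ of maximum degree 3, with $D$ leaves on each side. It has the following property, which survives when edges are replaced by odd paths:
\begin{equation}\label{balance}
\text{deleting equally many leaves from the two sides leaves a perfect matching.}
\end{equation}

The graph $G$ is bridgeless by (G1) and (G2), so it has a perfect matching $M_0$ by Petersen's theorem. Start with the weights $m_0=1+1_{M_0}$.

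Let $S\subseteq V$ be non-empty with $|\partial S|\le|S|/\log^9n$, and let $S_4$ be its preimage in $\hat G$. Four applications of Lemma~\ref{lem:nest} give sets $S_4\supseteq S_3\supseteq\dots\supseteq S_0$ and graphs $\Pi_4,\dots,\Pi_1$. The steps of $\Pi_i$ lie in $S_i$, and every vertex within distance 4 of $S_{i-1}$ has degree at least $0.99\Delta$ in $\Pi_i$. Also $|\partial S_0|\le|S_0|/\log n$. So some vertex of $S_0$ has at least $\Delta/2$ steps inside $S_0$, and we can greedily pick $2^{\ell/2-6}$ vertices of $S_0$ at pairwise distance more than $\ell/2+2$ in $G$. We move each to a neighbor if we need it on the other side.

The gadget is built from these vertices in four rounds. Round $i$ is one application of Lemma~\ref{lem:connect} to $\Pi_i$. At all times the subgraph has at most $D\log^{O(1)}n\le K^2$ vertices and is at least $10^{-5}\ell$-clean.

\medskip\noindent
{\bf Round 1.} Place the vertices of $B_0$ on the correct sides, and replace its edges by paths. This gives an odd subdivision $B$ of $B_0$. In the same round create disjoint even cycles $Z_1,\dots,Z_q$, where $q=D\log^{O(1)}n$ is fixed in advance to be at least $|B|$.

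\medskip\noindent
{\bf Round 2.} The paths added in this round are called {\bf wires}. Label each $Z_i$ in cyclic order as
\[ t_0,\ u_1,\dots,u_k,\ t_1,t_2,t_3,\ v_k,\dots,v_1, \]
and join $u_j$ to $v_j$ by a wire for each $j$. Call $Z_i$ together with these wires a {\bf switch}, and call $t_0,\dots,t_3$ its terminals. Either perfect matching of $Z_i$, together with the wires, forms two paths that cover the switch. One of them pairs the terminals as $t_0t_1,t_2t_3$, and the other as $t_0t_3,t_1t_2$.

Join one terminal of $Z_i$ to one terminal of $Z_{i+1}$ by a wire, for each $i<q$. Join each vertex of degree at most 2 in $B$ to its own terminal by a wire. The number of these vertices is even, because $B$ has an even number of vertices and an even number of leaves. Join the remaining terminals in pairs by wires. Each terminal is used exactly once.

\medskip
The {\bf hub} $W$ is the vertex set built so far. Each leaf of $B$ has one unused edge. This is a port, and its sign is the side of the leaf. Each interior vertex of a wire also has one unused edge, whose other end we call a {\bf guard}. Add all these edges, and the two other edges at each guard. Let $W^+$ consist of $W$ and the guards. The ends outside $W^+$ of the edges leaving $W^+$ are distinct, and we call them {\bf outer} vertices.

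Give weight 1 to the ports, weight 4 to the edges from wires to guards, and weight 0 to the other edges at guards. The weights at an outer vertex now fall short of 4 by 0, 1 or 2. The shortfall is at most 1 at the end of a port.

The set $W^+$ has equally many vertices on the two sides. So $m_0$ has the same total on the edges leaving $W^+$ from either side. The new weights also have this property. Hence the outer vertices on the two sides have the same total shortfall.

\medskip\noindent
{\bf Round 3.} Pair the units of shortfall on opposite sides, and join each pair by a {\bf repair path}. An outer vertex has two free darts, so this is possible. A repair path has odd length. Add $+1,-1,\dots,+1$ to the weights along it. Now the weights add up to 4 at every vertex outside $W$, and the edges of repair paths have weights in $\{0,1,2,3\}$.

Add, as a pendant edge, every unused edge at an outer vertex or at an interior vertex of a repair path. Call the new vertices {\bf tips}. The outer end of each port is adjacent to a tip; single out one such tip for each port.

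\medskip\noindent
{\bf Round 4.} Join all the tips into one cycle, the {\bf rim}. Order them so that the $2D$ singled-out tips are evenly spaced among the tips. This completes the gadget, which lies in $S$.

\medskip
The rim and the outer ends of the ports can be partitioned into $2D$ connected {\bf cells}. Each cell contains the outer end of one port and has at most $\lambda=\log^{O(1)}n$ vertices. The remaining vertices of the gadget are called {\bf inner}. Every edge of $G$ at an inner vertex belongs to the gadget.

\subsection{Verifying the properties}

Take a maximal family of vertex-disjoint gadgets. It is non-empty, since $\partial V=\emptyset$. All edges whose weights have not been changed keep their weights $m_0$. Let $U^*$ be the set of vertices that are not inner vertices of any gadget.

\medskip\noindent
{\bf (H1).} The vertices of $U^*$ have weights $2,1,1$. For the outer end of a port this is because its two other edges have positive weights adding up to 3. The set $U'$ is the complement of the union of the sets $W^+$, so it has even size. At an interior vertex of a repair path with weights $2,2,0$, the edges of weight 2 are the increased edge and the pendant edge. So a path of weight-2 edges contains at most two increased edges and two pendant edges if it has more than one edge.

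\medskip\noindent
{\bf (H2).} Suppose a chain enters an interior vertex of a repair path along that path. The first chain can leave by the pendant edge. So can the second, unless the next edge of the repair path has weight 0. In that case it follows that edge, and can leave by the pendant edge at the next vertex. A chain that enters by the pendant edge moves onto the repair path. From any other vertex of $U\setminus U^*$, a chain reaches a tip or an interior vertex of a repair path within three steps. This gives (H2).

\medskip\noindent
{\bf (H3).} Let $S\subseteq U^*$, and let $t$ be the number of edges of $G^*$ leaving $S$, including ports. Each cell that meets $S$ contributes one of its own edges, or its port. So $S$ has at most $\lambda t$ vertices in gadgets. The rest of $S$ is a set $R$ with $|\partial R|\le t+3\lambda t$. By maximality, $|R|\le|\partial R|\log^9n$. Hence $|S|\le t\log^{O(1)}n$.

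By the max-flow min-cut theorem we can route every vertex of $U^*$ to a leaf within $G^*$, using each edge $\log^{O(1)}n$ times. Every other vertex of $U'$ is joined to $U^*$ by at most two live edges, and continues along the route from there.

\medskip\noindent
{\bf (H4).} A cut of $\Gamma$ with $t$ edges defines a cut of $G^*$. Extend it to $G$ by putting the inner vertices of each gadget on the side of its hub. Any additional crossing edge has an end in a cell that lies partly on the wrong side. Such a cell, together with its port, contains one of the $t$ edges. So the cut of $G$ has at most $(1+3\lambda)t$ edges. Each side contains a hub, and hence at least $2D\ge2K$ vertices. By (G2), $t\ge K/(1+3\lambda)$.

\medskip\noindent
{\bf (H5).} Since $b=0$, we can use \eqref{balance} to match the vertices of each $B$ that are not covered by ports in $M$. Choose a perfect matching of each $Z_i$. The interior vertices of the wires are matched to the guards. This extends $M$ to a perfect matching of $G$. Its complement $F$ is a 2-factor that contains all the wires.

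Every cycle of $F$ passes through a switch. Indeed, a cycle that meets $U$ contains a port, and so meets some $B$. The vertices of degree 3 in $B$ are pairwise non-adjacent, so a cycle that meets $B$ contains a vertex of smaller degree in $B$, and hence the wire at that vertex. Every wire ends on a switch.

Choose the matchings of the $Z_i$ to minimize the number of cycles of $F$. If the two paths of a switch lay on different cycles, changing its matching would merge them. So each switch lies on one cycle. Consecutive switches are joined by a wire, so each hub lies on one cycle. The paths of $G_U-M$ connect the hubs, so $F$ is a Hamilton cycle. \qed

\section{Exploring the rounding}\label{sec:explore}

We compare the rounding with the same process on a tree. Let $\TT$ be the universal cover of a component of $G_U$. Perform the rounding on $\TT$, with independent pairings and coins. Say that two vertices of $\TT$ are {\em related} if they are joined by a path of at most $L$ edges lying in one link, trail, half-path or strand. Let $N_j(v)$ be the set of vertices that can be reached from $v$ by at most $j$ moves between related vertices. Then $|N_8(v)|\le Q$, and $u\in N_j(v)$ if and only if $v\in N_j(u)$.

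\begin{lemma}\label{lem:tree}
The rounding on $\TT$ is almost surely defined, and has the following properties.
\begin{itemize}
\item[\rm(i)] The trail through an odd edge continues in its two directions as independent copies of the first chain in \eqref{chains}. The same holds for the half-path through an edge, given that it exists. It holds for strands with the second chain.
\item[\rm(ii)] Each of these paths has more than $L$ edges with probability at most $n^{-10}$.
\item[\rm(iii)] With probability at least $1-Q^22^{-cg}$, the set $N_8(v)$ does not contain two lifts of the same vertex.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that the chains stop quickly. Give the darts of $e$ the weight $\pi=m(e)(4-m(e))$ for the first chain, and $\pi=4-m(e)$ for the second. The flow $\pi(e)p_i(e,f)$ is symmetric in $e$ and $f$, so $\pi$ is sub-invariant. Let $P$ be the transition operator on functions $\varphi$ that vanish on darts entering a leaf. Then $P$ is a contraction in $L^2(\pi)$, and
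\[ \langle\varphi,\varphi-P\varphi\rangle_\pi\ge\frac12\sum_{a\to a'}(\varphi(a)-\varphi(a'))^2, \]
where the sum is over the transitions of positive probability.

At a vertex of $U^*$ all non-backtracking transitions are possible, and they connect its six darts. So (H2) and (H3) join every dart to a dart entering a leaf by a sequence of transitions, taken in either direction, with each transition used $O(\La)$ times in all. Therefore
\[ \sum_a\varphi(a)^2\le O(\La)\sum_{a\to a'}|\varphi(a)^2-\varphi(a')^2|. \]
By Cauchy--Schwarz, $\langle\varphi,\varphi-P\varphi\rangle_\pi\ge c\La^{-2}\|\varphi\|_\pi^2$. So $\|(I+P)/2\|\le1-c\La^{-2}$. Making a chain lazy only delays its stopping. Hence each chain survives $t$ steps with probability $O(\sqrt n)e^{-ct/\La^2}$. This shows that (i) implies (ii), and that the paths in question are almost surely finite.

For trails, (i) is immediate from Stage 0. Now reveal the process outwards from one edge. Each new link brings an independent pairing, and each trail or half-path met for the first time brings an independent coin. So if $m(e)\ne2$, the configurations on the two sides of $e$ are independent given $m'(e)$ and $1_M(e)$. At an end of a link, the two odd edges receive the same increment with probability $1/3$. Given $m'$ on the link, the increments at its two ends are independent, by the symmetry between the two odd edges at an end.

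It follows that $(m',M)$ can be generated as follows. Working outwards, give each edge $e$ a set of $m(e)$ colors from $\{1,2,3,4\}$. At each vertex, distribute the colors that are not on the incoming edge uniformly at random. Let $m'(e)$ count the colors $1,2$ on $e$, and let $M$ consist of the edges with color 1. Statement (i) for half-paths and strands now follows from the symmetry between the colors.

For (iii), note that by (H2) any specified 11 consecutive steps of either chain have probability at most $1-c$. So
\begin{equation}\label{decay}
\Pr(\text{a given path of $t$ edges lies in one trail, half-path or strand})=O(2^{-ct}).
\end{equation}
Root $\TT$ at $v$, and suppose that $z,z'\in N_8(v)$ are distinct lifts of the same vertex. They are at distance at least $g$. So one of them, say $z'$, is at distance at least $g/2$ from the path joining $v$ to the other. Let $u$ be the ancestor of $z'$ at distance $k=\lfloor g/3\rfloor$. By the girth condition, $u$ and $z$ determine $z'$.

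A vertex lies in $N_8(v)$ exactly when its path from $v$ splits into at most eight pieces of the kind that define related vertices. Hence $u\in N_8(v)$, and the path from $u$ to $z'$ has $k/8$ consecutive edges on one trail, half-path or strand. Moreover, the event $\{u,z\in N_8(v)\}$ depends only on the configuration along two paths that do not pass below $u$.

Links have at most four edges, and every possible state of an edge has probability at least $c$. So, by the conditional independence above, conditioning on $\{u,z\in N_8(v)\}$ multiplies the probability in \eqref{decay} by $O(1)$ for any descending path that starts at least five edges below $u$. Summing over $u$ and $z$, the probability of failure is at most $\mathbf E|N_8(v)|^2\cdot O(k2^{-ck})$. This proves (iii).
\end{proof}

We return to $G_U$. To {\bf explore} from a vertex $v\in U$ is to reveal random choices in the following nested way.
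\begin{itemize}
\item To find $m'$ at a vertex, follow the trails through it, revealing pairings on the way, and then reveal their coins.
\item To find $M$ at a vertex, follow its half-path, finding $m'$ at each vertex, and then reveal its coin.
\item Follow the strand through $v$, finding $M$ at each vertex.
\end{itemize}
Before revealing a pairing we visit the whole link. The exploration {\bf fails}, and stops, as soon as the visited edges contain a cycle or a path being followed turns out to have more than $L$ edges. It visits at most $Q$ vertices and reveals at most $3Q$ variables.

We can couple it with the exploration in $\TT$ from a lift $\tilde v$ of $v$. The two agree until the first one fails, and a cycle in $G_U$ corresponds to two visited lifts of one vertex. The exploration in $\TT$ stays in $N_4(\tilde v)$. Put $\e=K^{-5}$.

\begin{lemma}\label{lem:explore}
For every $x\in U$,
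\begin{align}
&\sum_{v\in U}\Pr(\text{the exploration from $\tilde v$ visits a lift of $x$})\le Q,\label{visit}\\
&\sum_{v\in U}\Pr(\text{the exploration from $v$ visits $x$ and fails})\le\e.\label{fail}
\end{align}
In particular, each exploration fails with probability at most $\e$.
\end{lemma}

\begin{proof}
The law of the process is invariant under the covering transformations. So, instead of summing over $v\in U$ and all lifts of $x$, we may fix one lift $\tilde x$ and sum over all $\tilde v\in\TT$. Only the vertices $\tilde v\in N_4(\tilde x)$ contribute, and there are at most $Q$ of them. This gives \eqref{visit}.

For these $\tilde v$ we have $N_4(\tilde v)\subseteq N_8(\tilde x)$. So failures caused by cycles contribute at most $Q^32^{-cg}$ to \eqref{fail}, by Lemma~\ref{lem:tree}(iii). The same exchange of sums, with Lemma~\ref{lem:tree}(ii), shows that failures caused by long paths contribute $O(nQn^{-10})$. The total is at most $\e$ when $C$ is large.
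\end{proof}

We now apply the Lov\'asz Local Lemma in the following form \cite{HSS}. Suppose that bad events $\mathcal B$ are determined by independent variables, and write $\mathcal B\sim\mathcal A$ if two events depend on a common variable. Suppose that numbers $x_{\mathcal B}\in(0,1)$ satisfy $\Pr(\mathcal B)\le x_{\mathcal B}\prod_{\mathcal B'\sim\mathcal B}(1-x_{\mathcal B'})$. Then with positive probability no bad event occurs. Conditioning on this multiplies the probability of any event $\mathcal A$ by at most $\prod_{\mathcal B\sim\mathcal A}(1-x_{\mathcal B})^{-1}$.

Our bad events are the individual failing runs of the explorations from the vertices of $U$. Each specifies the values of at most $3Q$ variables. By \eqref{fail}, the bad events that involve a given variable have total probability at most $\e$. So we can take $x_{\mathcal B}=2\Pr(\mathcal B)$. Let $\Pr^*$ be the distribution conditioned on no exploration failing. Suppose an event $\mathcal A$ can be decided by revealing at most $k$ variables adaptively. Applying the lemma to each run of that procedure gives
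\begin{equation}\label{HSS}
\Pr^*(\mathcal A)\le e^{4\e k}\,\Pr(\mathcal A).
\end{equation}

\section{Cuts: Proof of Lemma~\ref{lem:round}}\label{sec:cuts}

Property (a) holds whenever no exploration fails. For its second statement, note that the union of a strand and a half-path that meets it is acyclic, so their intersection is connected. At each common vertex in $U$, the strand contains exactly one of the two edges of the half-path. So the intersection is a single edge.

We show that (b) and (c) hold with positive probability under $\Pr^*$. Write $\kappa=\kappa(\s)$, and let $E_\s$ be the set of the $\kappa$ live edges with $w_e\ne0$.

\subsection{The imbalance}

By \eqref{flux}, the explorations from one end of each edge of $E_\s$ determine $\s\cdot b_1$ and $\s\cdot b_2$, if they succeed. They reveal at most $3Q\kappa$ variables.

Given the pairings, $\s\cdot b_1$ is a sum of terms with independent random signs, one for each of the at most $2\kappa$ trails that meet $E_\s$. Each term is a quarter of the alternating sum of $w$ along the trail, so its size is at most $1/2$. Given the pairings and the Stage 1 coins, $\s\cdot b_2$ is a sum of at most $\kappa$ terms $\pm\frac12\s\cdot a_P$ with independent random signs. Hoeffding's inequality and \eqref{HSS} give
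\begin{equation}\label{heavy}
\Pr^*\Big(\max_i|\s\cdot b_i|>\kappa/Q^5\Big)\le4\exp\Big(12\e Q\kappa-\frac{\kappa}{2Q^{10}}\Big)\le4e^{-\kappa/Q^{11}}.
\end{equation}

Now let $\s$ be light. By Lemma~\ref{lem:count}, it is the only light vector up to sign, and $y$ takes only the values $\pm1$. So $w_e=\pm2$ on $E_\s$. The alternating sum of $w$ along a path between leaves is therefore $\pm2$ if the path has an odd number of edges in $E_\s$, and $0$ otherwise. Call the path {\em unbalanced} in the first case.

Put $Y=\sum_{v\in U'}y(v)$, which is even because $|U'|$ is. Since $\sum_em(e)w_e=4Y$, the set $E_\s$ contains an even number of odd edges. So the number of unbalanced trails is even, and $\s\cdot b_1=0$ with probability at least $1/(2\kappa+1)$. If $\s\cdot b_1=0$, then $\sum_em'(e)w_e=2Y$, so $E_\s$ contains an even number of edges with $m'=1$. Then the number of unbalanced half-paths is even, and $\s\cdot b_2=0$ with conditional probability at least $1/(\kappa+1)$.

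These two statements assume that the trails and half-paths meeting $E_\s$ are defined and end at leaves. Allowing for failed explorations, we find that the explorations from $E_\s$ succeed and give $\s\cdot b=0$ with probability at least
\[ \frac1{(2\kappa+1)(\kappa+1)}-3\kappa\e\ge\frac1{7K_1}. \]
Applying \eqref{HSS} to the complementary event gives
\begin{equation}\label{light}
\Pr^*(\s\cdot b=0)\ge1-e^{12\e Q\kappa}\Big(1-\frac1{7K_1}\Big)\ge\frac1{8K_1}.
\end{equation}

\subsection{Paths across a cut}

Fix a heavy $\s$. For a live edge $e=uv$, run the first chain from the dart of $e$ that enters $v$. Suppose it traverses $r$ further edges and stops at the leaf of the port $f$ of the hub $h$. Define
\[ \eta(e,v)=(-1)^rs(f)\s(h), \]
and define $\eta(e,u)$ independently in the same way. In $\TT$ the edge $e$ lies on a half-path $P$ with probability at least $1/2$. Given this, $|\s\cdot a_P|$ is distributed as $|\eta(e,u)+\eta(e,v)|$, by Lemma~\ref{lem:tree}(i). Call $e$ {\bf ambiguous} if this is non-zero with probability at least $1/20$.

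\medskip\noindent
{\bf Step 1.} There are at least $\kappa/(4\La)$ ambiguous edges.

If $e=uv$ is not ambiguous, then by independence there are values $t_e(v)=-t_e(u)$ that $\eta(e,v)$ and $\eta(e,u)$ take with probability more than $0.9$. Let $e$ and $f$ be two such edges at $v$. The chain passes from $e$ to $f$ with probability at least $1/4$, so $\eta(e,v)=t_f(v)$ with probability more than $0.1$. Hence $t_e(v)=t_f(v)$.

At a leaf, $t$ agrees with $y$. So if neither $e=uv$ nor any edge on the routes of $u$ and $v$ is ambiguous, then $w_e=t_e(u)+t_e(v)=0$. Thus each edge of $E_\s$ can be charged to an ambiguous edge. By (H3), no edge is charged more than $1+3\La$ times.

\medskip\noindent
{\bf Step 2.} Many ambiguous edges give many half-paths.

We perform $t=\lceil\kappa/(1200\La Q^2)\rceil$ trials. Before a trial, let $R$ be the set of vertices visited so far, so that $|R|\le Q(t-1)$. By \eqref{visit}, there are at most $100Q|R|$ vertices $v$ for which the exploration from $\tilde v$ visits a lift of $R$ with probability more than $1/100$. These vertices cover at most $300Q^2(t-1)<\kappa/(4\La)$ edges. So we can choose an ambiguous edge $e$ with an end $v\in U$ that is not among them.

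Explore from $v$, and abort if the exploration is about to visit $R$. The trial is a success if the exploration is completed and shows that $e$ lies on a half-path $P$ with $\s\cdot a_P\ne0$. Only unrevealed variables are used. So, whatever happened earlier, the probability of success is at least
\[ \frac1{40}-\frac1{100}-\e\ge\frac1{100}. \]
Different successes give different half-paths. By the Chernoff bound, there are fewer than $t/200$ successes with probability at most $e^{-t/800}$. The trials reveal at most $3Qt$ variables, and $t/200\ge\kappa/Q^3$. So \eqref{HSS} gives
\begin{equation}\label{cross}
\Pr^*\big(\text{fewer than $\kappa/Q^3$ half-paths have $\s\cdot a_P\ne0$}\big)\le e^{-t/1000}\le e^{-\kappa/Q^{11}}.
\end{equation}

The same two steps prove (c), for half-paths with the first chain and for strands with the second. Given $X$, let $\eta(e,v)$ indicate whether the chain stops at a hub in $X$. Call an edge $e=uv$ of $G^*$ ambiguous if $\eta(e,u)\ne\eta(e,v)$ with probability at least $1/20$. In $\TT$, an edge of $G^*$ lies on a half-path with probability at least $1/2$, and on a strand with probability at least $1/2$. At vertices of $U^*$, both chains make each non-backtracking transition with probability at least $1/3$, and the routes of these vertices lie in $G^*$. So Step 1 gives at least $d(X)/(4\La)$ ambiguous edges. Step 2 then shows that (c) fails for $X$ with $\Pr^*$-probability at most $2e^{-d(X)/Q^{11}}$.

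By \eqref{union}, the probabilities in \eqref{heavy} and \eqref{cross}, summed over all heavy $\s$, and the failure probabilities for (c), summed over all $X$, add up to $o(1/K_1)$. Together with \eqref{light}, this shows that (a), (b) and (c) hold simultaneously with positive probability. \qed

\vskip5mm
\noindent
{\bf Final Remark.} Apart from excluding bridges, condition (G2) is used only for (H4). It has to be polylogarithmic because the strands have polylogarithmic length, and the correcting paths must be sparse enough that no strand meets two of them. A natural next step towards Thomassen's conjecture is to replace (G2) by cyclic edge-connectivity $(\log\log n)^{O(1)}$. This would need a way of correcting the imbalance across a cut that is smaller than the length of a strand.

\begin{thebibliography}{99}

\bibitem{AHL} N. Alon, S. Hoory and N. Linial, The Moore bound for irregular graphs, {\em Graphs and Combinatorics} 18 (2002), 53--57.

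\bibitem{AF} M. Anastos and A. Frieze, Hamilton cycles in random graphs with minimum degree at least 3: an improved analysis, arXiv:1906.01433.

\bibitem{Be} V. E. Bene\v{s}, {\em Mathematical Theory of Connecting Networks and Telephone Traffic}, Academic Press, 1965.

\bibitem{BF} T. Bohman and A. Frieze, Hamilton cycles in 3-out, {\em Random Structures and Algorithms} 35 (2009), 393--417.

\bibitem{BJ} D. Brada\v{c} and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.

\bibitem{BFU} A. Broder, A. Frieze and E. Upfal, Existence and construction of edge-disjoint paths on expander graphs, {\em SIAM Journal on Computing} 23 (1994), 976--989.

\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.

\bibitem{EJ} J. Edmonds and E. L. Johnson, Matching: a well-solved class of integer linear programs, in {\em Combinatorial Structures and Their Applications}, Gordon and Breach, 1970, 89--92.

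\bibitem{Ga} H. N. Gabow, Using Euler partitions to edge color bipartite multigraphs, {\em International Journal of Computer and Information Sciences} 5 (1976), 345--355.

\bibitem{GKK} A. Goel, M. Kapralov and S. Khanna, Perfect matchings via uniform sampling in regular bipartite graphs, {\em ACM Transactions on Algorithms} 6 (2010).

\bibitem{HSS} B. Haeupler, B. Saha and A. Srinivasan, New constructive aspects of the Lov\'asz Local Lemma, {\em Journal of the ACM} 58 (2011).

\bibitem{HMMP} J. Hyde, N. Morrison, A. M\"uyesser and M. Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.

\bibitem{JS} F. Jaeger and T. Swart, Problem session, in {\em Combinatorics 79}, Annals of Discrete Mathematics 9 (1980), 305.

\bibitem{Ja} S. Janson, Large deviations for sums of partly dependent random variables, {\em Random Structures and Algorithms} 24 (2004), 234--248.

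\bibitem{Ka} D. R. Karger, Random sampling in cut, flow, and network design problems, {\em Mathematics of Operations Research} 24 (1999), 383--413.

\bibitem{Ko} M. Kochol, Snarks without small cycles, {\em Journal of Combinatorial Theory B} 67 (1996), 34--47.

\bibitem{MM} E. M\'a\v{c}ajov\'a and J. Maz\'ak, Cubic graphs with large circumference deficit, {\em Journal of Graph Theory} 82 (2016), 433--440.

\bibitem{Mo} R. Montgomery, Spanning trees in random graphs, {\em Advances in Mathematics} 356 (2019), 106793.

\bibitem{RW} R. W. Robinson and N. C. Wormald, Almost all cubic graphs are Hamiltonian, {\em Random Structures and Algorithms} 3 (1992), 117--125.

\bibitem{Sch} A. Schrijver, {\em Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem{SJ} A. Sinclair and M. Jerrum, Approximate counting, uniform generation and rapidly mixing Markov chains, {\em Information and Computation} 82 (1989), 93--133.

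\end{thebibliography}

\end{document}
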